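# Stability and uniqueness of multi-solitons of the three-dimensional nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the nonlinear Schrödinger equation in $\mathbb R^3$ with a smooth nonlinearity, we prove that a sum of stable solitons with arbitrary distinct velocities is orbitally stable in $H^1$. We also prove that the solution converging to such a sum is unique, with no assumption on the rate of convergence. Neither result needs any hypothesis on internal modes, resonances or embedded eigenvalues. We then obtain asymptotic stability of multi-solitons for data in the energy space, under one-soliton hypotheses. The main tool is a nonlinear estimate showing that separating localized structures exchange almost no charge.

## 1. Introduction

We consider
$$i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=f(|u|^2)u,\qquad x\in\mathbb R^3, \tag{1.1}$$
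where $f\in C^\infty([0,\infty))$ is real, $f(0)=0$, and $|f^{(k)}(s)|\le C_k(1+s)^{2-k}$ for all $k$. This includes the cubic, cubic–quintic and saturable nonlinearities.

By a *ground state* we mean a positive radial $H^1$ solution of $-\Delta Q+\omega Q=F(Q)$, $\omega>0$, with the usual nondegeneracy properties:

- The operator $-\Delta+\omega-f(Q^2)-2f'(Q^2)Q^2$ has one negative eigenvalue, and its kernel is spanned by the $\partial_lQ$.
- Along the resulting local branch, $\partial_\omega\|Q_\omega\|_2^2\ne0$.

We call $Q$ *stable* if this derivative is positive. This is Weinstein's criterion [We]. It holds, for example, for $f(s)=s-s^2$ and $\omega$ near $3/16$ [LR].

Fix $N\ge2$, ground states $Q_j$ with frequencies $\omega_j$, and distinct velocities $v_j\in\mathbb R^3$. Put
$$R_j[y,\alpha](x)=e^{i\alpha+iv_j\cdot x/2}Q_j(x-y).$$

### Previous results

Martel and Merle [MM] constructed solutions that converge to a sum of stable solitons. Outside the integrable one-dimensional case [KoT], the best results on such solutions known to us are the following.

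- **Orbital stability.** Martel, Merle and Tsai [MMT] proved $H^1$ stability when the relative velocities are large and the nonlinearity is flat at zero.
- **Uniqueness.** Côte and Friederich [CF] proved uniqueness among solutions converging like $t^{-K}$ with $K$ large. Cao, Su and Zhang [CSZ] lowered the rate to $t^{-2-}$ for the mass-critical power. Uniqueness without a rate is known for gKdV [Ma], but has remained open for NLS.
- **Asymptotic stability.** Perelman [Pe] and Rodnianski, Schlag and Soffer [RSS1, RSS2] treated localized perturbations, assuming that the linearized operators have no nonzero eigenvalues and no resonances. See [CM] for one-dimensional supercritical equations. Deng, Soffer and Yao [DSY] proved endpoint Strichartz estimates for linear charge transfer models with straight trajectories. Their stated aim was to remove the localization and smoothness assumptions from the nonlinear theory.

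### New results

**Theorem 1 (orbital stability).** *Let all $Q_j$ be stable. For each $\eta>0$ there are $\delta_0,T_*>0$ with the following property. Suppose $t_0\ge T_*$, $|y_j-v_jt_0|\le\delta_0t_0$, and $\|u(t_0)-\sum_jR_j[y_j,\beta_j]\|_{H^1}\le\delta_0$ for some phases $\beta_j$. Then $u$ exists on $[t_0,\infty)$, and there are $C^1$ functions $x_j,\alpha_j$ such that*
$$\Big\|u(t)-\sum_jR_j[x_j(t),\alpha_j(t)]\Big\|_{H^1}+\sum_j|\dot x_j(t)-v_j|\le\eta\qquad(t\ge t_0). \tag{1.2}$$

**Theorem 2 (uniqueness).** *Let all $Q_j$ be stable. Suppose a solution satisfies $\|u(t)-\sum_jR_j[y_j(t),\beta_j(t)]\|_{H^1}\to0$ as $t\to\infty$, where $y_j,\beta_j$ are continuous and $|y_j-y_k|\to\infty$ for $j\ne k$. Then there are constants $x_j^0,\alpha_j^0$ such that, for every $M$,*
$$\Big\|u(t)-\sum_jR_j\big[x_j^0+v_jt,\ \alpha_j^0+(\omega_j-|v_j|^2/4)t\big]\Big\|_{H^1}=O(t^{-M}). \tag{1.3}$$
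*For given constants, there is at most one solution for which the left side of (1.3) tends to zero.*

For asymptotic stability we use either of two one-soliton hypotheses.

**(AS)** Every solution starting $H^1$-close to $Q_j$ equals a soliton plus a free wave plus $o_{H^1}(1)$ as $t\to\infty$. The soliton lies on the branch of $Q_j$, with fixed nearby frequency and velocity, and time-dependent position and phase.

Theorems of this type, allowing internal modes under a Fermi golden rule, are in [Ba, Cu].

**(D)** Let $\mathcal L_j=i(\Delta-\omega_j+DF(Q_j))$, a real-linear operator. Let $P_j$ be the spectral projection that removes its generalized kernel and, if $Q_j$ is not stable, its pair of simple real eigenvalues $\pm\nu_j$. For some $\sigma\ge2$,
$$\|\langle x\rangle^{-\sigma}e^{t\mathcal L_j}P_j\langle x\rangle^{-\sigma}\|_{L^2\to L^2}\lesssim\langle t\rangle^{-3/2}.$$

This holds when there are no other eigenvalues and no threshold resonances [RSS1, ES]. For the cubic equation it follows from [Sc, LY, Ki].

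**Theorem 3 (asymptotic stability).** *Let $u$ be a solution satisfying (1.2) with $\eta$ sufficiently small.*

*(a) Suppose each $Q_j$ is stable and satisfies (AS). Then for $2<q<6$, the $L^q$ distance from $u(t)$ to the set of sums of $N$ solitons, one from each branch, tends to zero.*

*(b) Suppose each $Q_j$ satisfies (D). Then there are $\omega_j^+$, $v_j^+$, $u_+\in H^1$ and functions $y_j,\beta_j$ such that*
$$\Big\|u(t)-\sum_je^{i\beta_j(t)+iv_j^+\cdot x/2}Q_{j,\omega_j^+}(x-y_j(t))-e^{it\Delta}u_+\Big\|_{H^1}\to0 .$$

For stable solitons, Theorem 1 shows that these conclusions hold on a full $H^1$ neighbourhood. Thus (b) is the energy-space theorem proposed in [DSY]. For the cubic equation, (b) applies to every solution that stays close to a multi-soliton.

Our proofs use dimension three and the cubic vanishing of $F$ at zero. They do not cover the non-smooth mass-subcritical pure powers.

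### Method

The obstacle in the energy method is that a wave emitted by one soliton might be absorbed by another. We show that this exchange is negligible, without analysing the dynamics inside the solitons.

An exterior Morawetz estimate, in the spirit of [LS], replaces each soliton by an effective source of radius $t^{1/3}$. A geometric counting argument then shows that two such sources interact weakly, even if their trajectories wander. We combine this with a monotonicity formula of the type used in [Gr, MMT].

### Notation and standard facts

Write $S(t)=e^{it\Delta}$, $L=i\partial_t+\Delta$, $\nabla_v=\nabla-iv/2$, $\langle a,b\rangle=\int a\bar b$ and $(a,b)=\operatorname{Re}\langle a,b\rangle$. Put
$$G(s)=\int_0^sf,\qquad W=f(|u|^2),\qquad \Pi=W|u|^2-G(|u|^2).$$
We use the free dispersive, local smoothing and endpoint Strichartz [KT] estimates. If $|\nabla\Theta|+|\Delta\Theta|\lesssim1/T$, Duhamel's formula gives
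$$\|[\Theta,S(s)]\phi\|_2\lesssim|s|T^{-1}\|\phi\|_{H^1}. \tag{1.4}$$

Solutions are the usual $H^1$ Strichartz solutions [Caz]. They conserve energy and obey the local conservation laws for mass and momentum. Data $H^1$-close to a bounded subset of $H^2$ have a uniform existence time and uniform local Strichartz bounds.

We use standard modulation [MMT]. A solution close to a well separated sum can be written as $u=\sum R_j+\varepsilon$, where $R_j=R_j[x_j(t),\alpha_j(t)]$ has $C^1$ parameters and $\|\varepsilon\|_{H^1}$ is comparable to the distance to such sums. Moreover,
$$(\varepsilon,\partial_\alpha R_j)=0,\qquad(\varepsilon,\partial_yR_j)=0,$$
$$|\dot x_j-v_j|+|\dot\alpha_j-\omega_j+|v_j|^2/4|\lesssim\|\varepsilon\|_{H^1}+e^{-c\min_{k\ne l}|x_k-x_l|}. \tag{1.5}$$
Let $H_j=-\nabla_{v_j}^2+\omega_j$, so that $H_jR_j=F(R_j)$. If $Q_j$ is stable, then by [We]
$$(H_j\phi,\phi)-(DF(R_j)\phi,\phi)\ge c\|\phi\|_{H^1}^2-C\big[(\phi,R_j)^2+(\phi,\partial_\alpha R_j)^2+|(\phi,\partial_yR_j)|^2\big]. \tag{1.6}$$
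The bracket may be replaced by the squared symplectic pairings of $\phi$ with the eight tangent vectors of the soliton family.

## 2. Absence of charge transfer

### 2.1 Setting and main estimate

Put $c_0=\frac1{100}\min_{j\ne k}|v_j-v_k|$, $\gamma=1/400$ and $r=r(t)=t^{1/100}$. Let $u$ be a solution on $[t_0,t_1]$, let $x_j$ be $C^1$ curves, and set
$$\Omega_\rho=\{x:|x-x_j(t)|\ge\rho\text{ for all }j\}.$$
In this section we assume only that, on $[t_0,t_1]$,
$$\begin{gathered}\|u\|_{H^1}\le A,\qquad\int_{B(x_j,r)}|u|^2\ge A^{-1},\qquad\|u\|_{H^1(\Omega_r)}\le\delta,\\ |\dot x_j-v_j|\le c_0,\qquad|x_j-v_jt|\le c_0t.\end{gathered} \tag{H}$$
Here $\delta$ is small and $t_0$ is large in terms of $A,f,v_j$. Implicit constants depend only on these data. By Sobolev's inequality,
$$\|W\|_{L^1\cap L^{3/2}(\Omega_r)}\lesssim\delta^2. \tag{2.1}$$

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on $|x|\le2$ and to $0$ on $|x|\ge3$. Define
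$$\chi_j=\chi\Big(\frac{x-x_j}{r}\Big),\quad\zeta_j=\chi\Big(\frac{x-v_jt}{2c_0t}\Big),\quad\zeta_0=1-\sum_{j\ge1}\zeta_j,\quad\theta=1-\sum_{j\ge1}\chi\Big(\frac{x-v_jt}{c_0t}\Big).$$
Then $\theta\chi_j=0$, and $\theta=1$ within distance $c_0t$ of $\operatorname{supp}\zeta_0$. Define the sources
$$\sigma_j=-\zeta_jF(u)-L(\chi_ju)=-(\zeta_j-\chi_j)F(u)-[L,\chi_j]u,\qquad\sigma_0=-\zeta_0F(u).$$
Write $\tilde\sigma_j=\sigma_j+\sigma_0$ and $\tilde\zeta_j=\zeta_j+\zeta_0$.

Choose either endpoint $t_*\in\{t_0,t_1\}$, and let $w_k$ solve $Lw_k=\sigma_k$, $w_k(t_*)=0$. The exterior field $u_{\rm ex}=(1-\sum\chi_j)u$ satisfies
$$u_{\rm ex}(t)=S(t-t_*)u_{\rm ex}(t_*)+\sum_{k=0}^Nw_k(t). \tag{2.2}$$

Partition $[t_0,t_1]$ into intervals $J_n=[T_n,T_{n+1}]$, where $T_0=t_0$ and $T_{n+1}=T_n+T_n^{1-\gamma}$. The last interval may be shorter. Note that $\sum T_n^{-2\gamma}\lesssim t_0^{-\gamma}$. Let $J_n^*$ be the union of $J_n$ and its neighbours, and put
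$$Y(J)=L^2(J;L^6+L^\infty),\qquad Y_n=\|\theta u\|_{Y(J_n^*)}.$$

**Proposition 2.1.** *For distinct $j,k\ge1$ and $|h|\le1$,*
$$\Big|\int_{J_n}\langle\tilde\sigma_j(t,\cdot+h),w_k(t)\rangle\,dt\Big|\lesssim\delta^2T_n^{-2\gamma}+\delta^4Y_n^2, \tag{2.3}$$
$$\|w_k(t)\|_{L^2(B(x_j,4r))}\lesssim\delta t^{-\gamma}, \tag{2.4}$$
$$\|\theta u\|_{Y([t_0,t_1])}\lesssim\|u_{\rm ex}(t_*)\|_2+\delta t_0^{-\gamma/2}. \tag{2.5}$$

The proof rests on two lemmas.

### 2.2 Effective sources

**Lemma 2.2.** *Let $T\ge t_0$ and let $I\subset[t_0,t_1]\cap[T,2T]$ be an interval. Suppose $T^{1/5}\le\rho\le T^{1/2}$ and $|I|\le\rho^3$. For $j\ge1$ we can write $\sigma_j=Lq+g+\mathcal N$ on $I$, where $q(t),g(t)$ are supported in $B(x_j(t),7\rho/2)$ and*
$$\|q\|_{L^\infty L^2}\lesssim\delta,\qquad\|g\|_{L^2L^2}\lesssim\delta\rho^{-1/2},\qquad\|\mathcal N\|_{L^1L^1}\lesssim\delta\rho^{3/2}.$$

*Proof.* At first let $\rho\in[10r(2T),T^{1/2}]$ be arbitrary.

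*Step 1: a moving frame.* The map sending $X$ to the centre of mass of $\chi((x-X)/\rho)|u|^2$ preserves $B(x_j,\rho/2)$ and has derivative $O(\delta^2)$ there. Let $X(t)$ be its fixed point. Put $z=x-X$ and $\chi^\rho=\chi(z/\rho)$. With $p=2\operatorname{Im}(\bar u\nabla_Vu)$, choose $V(t)$ so that the second identity below holds:
$$\int\chi^\rho z|u|^2=0,\qquad\int\chi^\rho p=0. \tag{2.6}$$
Then $X,V$ are $C^1$ and $|V|\lesssim1$.

Write $e=\dot X-V$ and $D=\nabla_V$. For a function $\varphi(z)$ and a vector field $m(z)$, the local conservation laws give
$$\frac d{dt}\int\varphi|u|^2=\int\nabla\varphi\cdot(p-e|u|^2),$$
$$\begin{aligned}\frac d{dt}\int m\cdot p={}&\int\partial_lm_k\big(4\operatorname{Re}(\overline{D_ku}D_lu)-e_lp_k\big)-\int|u|^2\Delta\operatorname{div}m\\&-2\int\Pi\operatorname{div}m-\dot V\cdot\int m|u|^2.\end{aligned} \tag{2.7}$$
Set
$$B(t)=\rho^{-1}\int_{2\rho\le|z|\le3\rho}|Du|^2,\qquad E(t)=\delta^2\rho^{-3}+\delta^2\rho^{-1}\|u\|_{L^6(\Omega_{\rho/2})}^2 .$$
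Differentiate (2.6), and use (2.1) and the lower bound on the mass in (H). This gives
$$|e|^2\lesssim\delta^2\rho B,\qquad|\dot V|\lesssim B+E. \tag{2.8}$$

*Step 2: a Morawetz estimate.* Let $a$ be smooth, radial and convex. Take it constant on $|z|\le1$, equal to $|z|$ on $|z|\ge4$, and with positive definite Hessian on $2\le|z|\le3$. Apply (2.7) with
$$m(z)=\chi(z/(c_0T))\,(\nabla a)(z/\rho).$$
This field is supported in $\Omega_{\rho/2}$, so $|\int m\cdot p|+\int|m||u|^2\lesssim\delta^2$. Derivatives of the outer cutoff contribute $O(\delta^2/T+E)$.

By Cauchy–Schwarz for the Hessian of $a$, the remaining term containing $e$ is at most half the positive term plus $C\delta^2\rho^{-1}|e|^2$. Hence (2.8) gives
$$\frac d{dt}\int m\cdot p\ge(c-C\delta^2)B-CE-C\delta^2/T.$$
With $\Lambda(\rho)=\rho^{-1}\int_I\|u\|_{L^6(\Omega_\rho)}^2dt$, we obtain
$$\int_IB\lesssim\delta^2(1+|I|\rho^{-3})+\delta^2\Lambda(\rho/2). \tag{2.9}$$

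*Step 3: removing the nonlinear term.* Put
$$g=-[L,\chi^\rho]u=-2\nabla\chi^\rho\cdot Du-(\Delta\chi^\rho)u+i(e\cdot\nabla\chi^\rho)u .$$
Then $\|g\|_2^2\lesssim\rho^{-1}B+\delta^2\rho^{-4}$ and $\|g\|_{6/5}\lesssim\rho\|g\|_2$.

Carry out this construction for every $j$. The function $\tilde u=(1-\sum_j\chi_j^\rho)u$ solves $L\tilde u=-W\tilde u+\sum_jg_j$ and equals $u$ on $\Omega_{4\rho}$. The endpoint Strichartz estimate, (2.1) and (2.9) yield
$$\Lambda(4\rho)\le C\delta^2(1+|I|\rho^{-3})+C\delta^2\Lambda(\rho/2).$$
Assume $C\delta^2\le8^{-10}$, and iterate down to radius comparable to $r(T)$. There we use the trivial bound $\Lambda\lesssim\delta^2T$. For $\rho$ and $I$ as in the statement,
$$\Lambda(\rho/2)\lesssim\delta^2+(r(T)/\rho)^{10}\delta^2T\lesssim\delta^2 .$$
Thus $\int_IB\lesssim\delta^2$, which proves the bound on $g$.

Finally take $q=(\chi^\rho-\chi_j)u$ and $\mathcal N=-(\zeta_j-\chi^\rho)F(u)$. Since $|F(u)|\lesssim|u|^3+|u|^5$, interpolation gives $\|\mathcal N\|_1\lesssim\delta^{3/2}\|u\|_{L^6(\Omega_{\rho/2})}^{3/2}$. Therefore
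$$\|\mathcal N\|_{L^1L^1}\lesssim\delta^{3/2}|I|^{1/4}(\delta^2\rho)^{3/4}\lesssim\delta\rho^{3/2}.\qquad\square$$

### 2.3 Interaction across long time gaps

Put $\varphi_j(I)=\int_IS(-s)\sigma_j(s)\,ds$. Say that $\varphi$ has *cost* at most $\mu$ on $I$ if
$$\varphi=\int_IS(-s)\Phi(s)\,ds+\sum_iS(-s_i)q_i,\qquad s_i\in I,\qquad\|\Phi\|_{L^1L^1}+\sum_i\|q_i\|_1\le\mu .$$
If also $\varphi'$ has cost at most $\mu'$ on $J$, the dispersive estimate gives
$$\|S(t)\varphi\|_\infty\lesssim\mu\operatorname{dist}(t,I)^{-3/2},\qquad|\langle\varphi,\varphi'\rangle|\lesssim\mu\mu'\operatorname{dist}(I,J)^{-3/2}. \tag{2.10}$$
Since $S(-s)Lq=i\partial_s(S(-s)q)$, Lemma 2.2 has two consequences:

- For each subinterval $I'\subset I$, the function $\varphi_j(I')-\int_{I'}S(-s)g\,ds$ has cost $O(\delta\rho^{3/2})$.
- We have $\|g\|_{L^1L^1}\lesssim\delta\rho^{5/2}$, so $\varphi_j(I)$ has cost $O(\delta\rho^{5/2})$. With $\rho=T^{1/3}$, this is $O(\delta T^{5/6})$.

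**Lemma 2.3.** *Let $j,k\ge1$ be distinct and $t_0\le T'\le T$. Let $I\subset[T',2T']$ and $J\subset[T,2T]$ be subintervals of $[t_0,t_1]$ with $\inf J-\sup I\gtrsim\tau:=T^{1-\gamma}$. Then*
$$|\langle\varphi_j(J),\varphi_k(I)\rangle|\lesssim\delta^2T^{-3\gamma}.$$
*The same holds if either function is translated by a vector of length at most $1$.*

*Proof.* If $T'\le T^{3/4}$, then (2.10) gives the bound $\delta^2\tau^{-3/2}T^{5/6+5/8}=\delta^2T^{-1/24+3\gamma/2}$, which suffices.

Assume $T'>T^{3/4}$. Apply Lemma 2.2 on $J$ and on $I$ with $\rho=T^{1/3}$, obtaining $g_j$ and $g_k$. We use only that their supports lie within $4\rho$ of the curves, so the translation is harmless.

*Step 1: geometry.* For $s\in I$ and $t\in J$, let
$$\xi(s,t)=\frac{x_j(t)-x_k(s)}{t-s},\qquad\mathbf e=\frac{v_j-v_k}{|v_j-v_k|}.$$
Since $\mathbf e\cdot(x_j(s)-x_k(s))\ge0$, we have $\mathbf e\cdot\xi\ge\mathbf e\cdot v_j-c_0$. Therefore
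$$\mathbf e\cdot(\xi(s,t)-\dot x_k(s'))\ge98c_0\quad\text{for all }s'. \tag{2.11}$$
In particular $\mathbf e\cdot\partial_s\xi=\mathbf e\cdot(\xi-\dot x_k(s))/(t-s)\gtrsim1/T$.

Let $\beta=1/36$. Call $s\in I$ *bad* if, for some $t_s\in J$, the set
$$E_s=\{t\in J:|\xi(s,t)-\xi(s,t_s)|\le2/\rho\}$$
has measure greater than $T^{1-\beta}$. We claim that the bad points are covered by at most $2T^\beta$ intervals of length $T^{3/4}$.

On $E_s$, the affine function $\ell_s(t)=x_k(s)+(t-s)\xi(s,t_s)$ is within $O(T^{2/3})$ of $x_j(t)$. Suppose $|E_s\cap E_{s'}|\ge\frac12T^{1-2\beta}$. Then $\ell_s-\ell_{s'}=O(T^{2/3})$ at two times separated by $\gtrsim T^{1-2\beta}$. Hence $\ell_s-\ell_{s'}=O(T^{2/3+2\beta})$ on $[0,2T]$. Evaluating at $s'$ and using (2.11) gives $|s-s'|\lesssim T^{13/18}$.

Take a maximal family of $n$ bad points separated by $\frac12T^{3/4}$. Since $13/18<3/4$, their sets $E_s$ have pairwise intersections of measure less than $\frac12T^{1-2\beta}$. Shrink each set to measure $T^{1-\beta}$, and apply Cauchy–Schwarz to the sum of the indicator functions:
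$$n^2T^{2-2\beta}\le T\big(nT^{1-\beta}+\tfrac12n^2T^{1-2\beta}\big).$$
Thus $n\le2T^\beta$, proving the claim.

*Step 2: bad times.* Make the covering intervals disjoint subintervals of $I$, and let $I_g$ be their complement in $I$. On each covering interval, apply Lemma 2.2 with the smaller radius $T^{1/4}$. It follows that
$$\varphi_k(I)-\int_{I_g}S(-s)g_k\,ds$$
has cost $O(\delta T^{5/8+\beta})$. Also, $\varphi_j(J)-\int_JS(-t)g_j\,dt$ has cost $O(\delta T^{1/2})$. By (2.10), these two errors contribute at most
$$C\delta^2\tau^{-3/2}T^{5/6+5/8+\beta}=C\delta^2T^{-1/72+3\gamma/2}.$$

*Step 3: good times.* It remains to estimate the pairing of $g_j$ on $J$ with $g_k$ on $I_g$. In the free kernel write $x=x_j(t)+x'$ and $y=x_k(s)+y'$. Then
$$\frac{|x-y|^2}{4(t-s)}=\frac{|x_j(t)-x_k(s)|^2}{4(t-s)}+\frac12\xi\cdot(x'-y')+O(\rho^2/\tau).$$
Dropping the last term costs $C\tau^{-3/2}(\rho^2/\tau)\delta^2\rho^5=C\delta^2T^{-1/6+5\gamma/2}$. What remains is bounded by
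$$C\tau^{-3/2}\iint_{I_g\times J}|\hat g_j(t,\xi/2)|\,|\hat g_k(s,\xi/2)|\,ds\,dt. \tag{2.12}$$

If $g$ is supported in a ball of radius $4\rho$, then $|\hat g|^2\lesssim|\hat g|^2*\rho^3\langle\rho\,\cdot\rangle^{-4}$. Consequently
$$\int|\hat g|^2d\nu\lesssim\rho^3\|g\|_2^2\,\sup_{\xi_0}\nu(B(\xi_0,1/\rho))$$
for every positive measure $\nu$.

For fixed $t$, the image of $ds$ under $\xi$ gives each such ball mass $O(T/\rho)$, by Step 1. For fixed $s\in I_g$, the image of $dt$ gives it mass at most $T^{1-\beta}$. Both sources satisfy $\|g\|_{L^2L^2}^2\lesssim\delta^2/\rho$. Cauchy–Schwarz therefore bounds (2.12) by
$$C\tau^{-3/2}(\delta^2T\rho)^{1/2}(\delta^2T^{1-\beta}\rho^2)^{1/2}=C\delta^2T^{-1/72+3\gamma/2}.$$
All these exponents are less than $-3\gamma$. $\square$

### 2.4 Proof of Proposition 2.1

Fix $n$, and put $T=T_n$ and $\tau=T^{1-\gamma}$. Let $a$ be the endpoint of $J_n^*$ on the side of $t_*$. Split
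$$w_k=w^{\rm far}+w^{\rm near},\qquad w^{\rm far}(t)=S(t-a)w_k(a).$$

*The far part.* Divide the interval between $t_*$ and $a$ into dyadic pieces. Sum (2.10) and Lemma 2.3 over these pieces, interchanging the roles of $j,k$ if $t_*=t_1$. This gives
$$\|w^{\rm far}\|_{L^\infty(J_n\times\mathbb R^3)}\lesssim\delta T^{-3/5},\qquad\Big|\int_{J_n}\langle\sigma_j(\cdot+h),w^{\rm far}\rangle\,dt\Big|\lesssim\delta^2T^{-2\gamma}. \tag{2.13}$$

*The near part.* Write $\sigma_k=Lq_k+\kappa_k$, where
$$q_k=(\zeta_k-\chi_k)u,\qquad\kappa_k=-[L,\zeta_k]u,\qquad\|q_k\|_{H^1}\lesssim\delta,\qquad\|\kappa_k\|_2\lesssim\delta/T.$$
On $J_n^*$, these functions and their translates by $h$ are supported in $B_k=B(v_kT,7c_0T)$. We have $w^{\rm near}=q_k+\psi$, with
$$\psi(t)=-S(t-a)q_k(a)-i\int_a^tS(t-s)\kappa_k(s)\,ds.$$

For $\phi_j,\phi_k$ supported in $B_j,B_k$ and $|s|\lesssim\tau$, we claim
$$\|S(s)\phi_k\|_{L^2(B_j)}\lesssim\frac\tau T\|\phi_k\|_{H^1},\qquad|\langle\phi_j,S(s)\phi_k\rangle|\lesssim\frac{\tau^2}{T^2}\|\phi_j\|_{H^1}\|\phi_k\|_{H^1}. \tag{2.14}$$
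The first bound follows from (1.4), and holds on any set at distance $\gtrsim T$ from $B_k$. For the second, choose $\Theta$ as in (1.4), equal to $1$ on $B_j$ and $0$ on $B_k$, with $\nabla\Theta$ supported at distance $\gtrsim T$ from both. The modulus of the pairing is
$$\Big|\int_0^s\langle S(s'-s)\phi_j,[\Theta,\Delta]S(s')\phi_k\rangle\,ds'\Big|.$$
Now apply the first bound to the left factor on $\operatorname{supp}\nabla\Theta$.

Thus $\|\psi\|_{L^2(B_j)}\lesssim\delta T^{-\gamma}$ and $|\langle q_j,\psi\rangle|\lesssim\delta^2T^{-2\gamma}$. With (2.13), the first of these bounds proves (2.4). Since $L\psi=\kappa_k$ vanishes on $B_j$,
$$\int_{J_n}\langle\sigma_j,w^{\rm near}\rangle\,dt=i\langle q_j,\psi\rangle\Big|_{\partial J_n}+\int_{J_n}\langle\kappa_j,\psi\rangle\,dt=O(\delta^2T^{-2\gamma}). \tag{2.15}$$
The same holds for the translate of $\sigma_j$.

*The region between the cones.* The function $\tilde w=q_k-S(t-a)q_k(a)$ vanishes at $a$ and is $O(\delta)$ in $H^1$. It satisfies
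$$L(\theta\tilde w)=-\zeta_kW\theta u+O_{L^2}(\delta/T).$$
Apply the Strichartz estimate to this equation and to the Duhamel integral of $\kappa_k$. With (2.1) and (2.13), we get
$$\|\theta w_k\|_{Y(J_n)}\lesssim\delta T_n^{-\gamma}+\delta^2Y_n. \tag{2.16}$$
By (2.1), we also have $\|\sigma_0\|_{L^2(J_n;L^1\cap L^{6/5})}\lesssim\delta^2Y_n$. Pairing this with (2.16), and adding (2.13) and (2.15), proves (2.3).

Finally, $\theta u=\theta u_{\rm ex}$ and $\|w_0\|_{L^2L^6}\lesssim\delta^2\|\theta u\|_Y$. Insert these facts and the square sum of (2.16) into (2.2). Absorbing $\delta^2\|\theta u\|_Y$ gives (2.5). $\square$

### 2.5 The mass inequality

Define
$$b_j=\sum_{k\ge1,\,k\ne j}(\chi_ku+w_k),\qquad u_j=u-b_j .$$
Then
$$Lb_j=-(1-\tilde\zeta_j)F(u),\qquad Lu_j=-\tilde\zeta_jF(u)=L(\chi_ju)+\tilde\sigma_j. \tag{2.17}$$

**Corollary 2.4.** *For $t\in[t_0,t_1]$ and either choice of $t_*$,*
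$$\int\chi_j|u(t)|^2\le\Big\|\Big(1-\sum_{k\ne j}\chi_k\Big)u(t_*)\Big\|_2^2+C\delta^2t_0^{-\gamma}+C\delta^4\|u_{\rm ex}(t_*)\|_2^2 .$$

*Proof.* We use the identity $\frac d{dt}(a,b)=(-iLa,b)+(a,-iLb)$. Since $(iLu_j,u)=0$ and $\chi_jLb_j=0$, (2.17) gives
$$\frac d{dt}\big[\|u_j\|_2^2+2(\chi_ju,b_j)\big]=2(i\tilde\sigma_j,b_j)=2\sum_{k\ge1,\,k\ne j}(i\tilde\sigma_j,w_k).$$
The bracket is at least $\int\chi_j(|u-b_j|^2+2\operatorname{Re}u\bar b_j)\ge\int\chi_j|u|^2$. At $t_*$ it equals the first term in the claimed bound. Apply (2.3) and (2.5) on the interval between $t_*$ and $t$. $\square$

## 3. Proof of Theorem 1

Fix a small $\delta\ll\eta$. Let $[t_0,t_1]$ be an interval on which $u=\sum R_j+\varepsilon$ with $\|\varepsilon\|_{H^1}\le\delta$. By (1.5), (H) holds with $2\delta$ in place of $\delta$. In this section, $o(1)$ denotes a quantity tending to zero as $\delta_0\to0$ and $t_0\to\infty$, uniformly in $t_1$. We show that $\|\varepsilon\|_{H^1}=o(1)$. The theorem then follows by continuity and the local theory.

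**The masses.** Corollary 2.4 gives $\int\chi_j|u|^2\le\|Q_j\|_2^2+o(1)$. Hence $(\varepsilon,R_j)\le o(1)$ for each $j$. Conservation of total mass gives $2\sum_j(\varepsilon,R_j)+\|\varepsilon\|_2^2=o(1)$. Therefore
$$|(\varepsilon,R_j)|\lesssim\|\varepsilon\|_2^2+o(1). \tag{3.1}$$

**A monotone energy.** Let $\Gamma_0(y)=\max_j(v_j\cdot y-|v_j|^2/2)$. Let $\Gamma$ be its convolution with a nonnegative radial mollifier of small radius, and put $\Gamma^*=y\cdot\nabla\Gamma-\Gamma$.

The function $\Gamma$ is convex. On $|y-v_j|\le10c_0$ we have $\nabla\Gamma=v_j$ and $\Gamma^*=|v_j|^2/2$. Put $\omega_0=\min\omega_j$. Since $y\cdot\nabla\Gamma_0-\Gamma_0=|\nabla\Gamma_0|^2/2$, the function $\Gamma^*$ is bounded. For a small enough radius, Jensen's inequality gives
$$\tfrac12\Gamma^*-\tfrac14|\nabla\Gamma|^2\ge-\omega_0/2.$$
With all coefficients evaluated at $y=x/t$, define
$$K(t)=\int|\nabla u|^2-G(|u|^2)-\nabla\Gamma\cdot\operatorname{Im}(\bar u\nabla u)+\tfrac12\Gamma^*|u|^2 .$$
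Conservation of energy and the local conservation laws give
$$\dot K=-\frac2t\int\nabla^2\Gamma\big(\nabla_{x/t}u,\overline{\nabla_{x/t}u}\big)+\frac1{2t^3}\int\Delta^2\Gamma\,|u|^2+\frac1t\int\Delta\Gamma\,\Pi .$$
All coefficients here, including $\nabla^2\Gamma\,y$ and $\nabla^2\Gamma(y,y)$, are bounded. Indeed, $\nabla^2\Gamma_0$ is a sum of terms $n\otimes n\,dS$ on pieces of planes on which $n\cdot y$ is constant.

On the support of $\nabla^2\Gamma(x/t)$ we have $\theta=1$. So (2.1) and (2.5) imply $K(t)\le K(t_0)+o(1)$.

**Coercivity.** Put
$$\mathcal K=K+\omega_0\|u\|_2^2+\sum_j(\omega_j-\omega_0)\int\chi_j|u|^2,\qquad\mathcal S_j=\int|\nabla Q_j|^2+\omega_jQ_j^2-G(Q_j^2).$$
The preceding bounds give $\mathcal K(t)\le\sum\mathcal S_j+o(1)$.

Expand $\mathcal K$ around $\sum R_j$. The linear terms vanish up to exponential tails, because $H_jR_j=F(R_j)$. Thus
$$\mathcal K=\sum\mathcal S_j+\mathcal Q(\varepsilon)+O(\|\varepsilon\|_{H^1}^3)+o(1),$$
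where
$$\mathcal Q(\phi)=\int|\nabla_{\nabla\Gamma}\phi|^2+\varpi|\phi|^2-\sum_j(DF(R_j)\phi,\phi), \tag{3.2}$$
$$\varpi=\tfrac12\Gamma^*-\tfrac14|\nabla\Gamma|^2+\omega_0+\sum_j(\omega_j-\omega_0)\chi_j .$$
We have $\varpi\ge\omega_0/2$ everywhere. On $B(x_j,2r)$ we have $\varpi=\omega_j$ and $\nabla\Gamma=v_j$.

Localize with a quadratic partition of unity at scale $r$, at a cost $O(r^{-2}\|\varepsilon\|_2^2)$, and apply (1.6) in each ball. This gives
$$\mathcal Q(\varepsilon)\ge c\|\varepsilon\|_{H^1}^2-C\sum_j(\varepsilon,R_j)^2.$$
With (3.1), we obtain $\|\varepsilon\|_{H^1}^2\lesssim\|\varepsilon\|_{H^1}^3+o(1)$, as required. $\square$

## 4. Regularity of pure multi-solitons

For uniqueness we need Proposition 2.1 with derivatives. We first show that the solution is smooth, starting from the Duhamel formula at infinity as in [Ta]. Write
$$\mathcal D\Phi(t)=-i\int_t^\infty S(t-s)\Phi(s)\,ds,\qquad\Phi_n=\|\Phi\|_{L^2([n,n+1];L^1\cap L^{6/5})}.$$
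Let $P_{>\lambda}$ be a smooth frequency cutoff, with $\lambda\ge1$.

**Lemma 4.1.** *For every unit cube $C$,*
$$\|\mathcal D\Phi\|_{Y([n,n+1])}+\sup_{[n,n+1]}\|\mathcal D\Phi\|_{L^2+L^\infty}\lesssim\sum_l\langle n-l\rangle^{-3/2}\Phi_l,$$
$$\|P_{>\lambda}\mathcal D\Phi\|_{L^2([n,n+1]\times C)}\lesssim\sum_l\min\big(\langle n-l\rangle^{-3/2},\lambda^{-1/4}\big)\Phi_l .$$
*The same holds for the retarded integral. The $\ell^1$ norm of the second kernel tends to zero as $\lambda\to\infty$.*

*Proof.* The bounds with $\langle n-l\rangle^{-3/2}$ follow from Strichartz estimates for $|n-l|\le1$, and from dispersion otherwise.

For $l\ne n$, the contribution of $[l,l+1]$ is a free wave of $L^2$ norm $O(\Phi_l)$. Local smoothing then gains $\lambda^{-1/2}$.

For $l=n$, divide $[n,n+1]$ into intervals of length $\tau\approx\lambda^{-1/2}$. Sources in the same subinterval contribute $O(\tau^{1/2}\Phi_n)$ in total, by the $L^\infty L^2$ Strichartz bound. The other sources give a free wave on each subinterval, and contribute $O((\tau\lambda)^{-1/2}\Phi_n)$. $\square$

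**Lemma 4.2.** *Let $u$ satisfy the hypothesis of Theorem 2. For every $m$, the quantity $\|u(t)\|_{W^{m,\infty}}+\|F(u(t))\|_{W^{m,1}}$ is bounded for large $t$.*

*Proof.* By modulation, $u=\sum R_j+\varepsilon$ with $\varepsilon\to0$ in $H^1$ and $\dot x_j\to v_j$. Thus $S(-t)u(t)\rightharpoonup0$. Since $F(u)\in L^\infty L^1$, it follows that $u=\mathcal DF(u)$.

For $0<|h|\le1$, put $w=(u(\cdot+h)-u)/|h|$. Then
$$w=\mathcal D(\mathcal Vw),\qquad\mathcal V=\int_0^1DF\big((1-s)u+su(\cdot+h)\big)\,ds .$$

*Boundedness.* By the local theory, $\|\nabla u\|_{L^2L^6}$ is bounded on unit intervals. Also $\|u\|_{L^{16}L^8}$, and hence $\|\mathcal V\|_{L^4L^2}$, is as small as we wish on late intervals of small length $2\tau$.

Split $w=w'+w''$, where $w'$ comes from $0<s-t<\tau$ in the Duhamel integral. Since $\|\mathcal Vw\|_1\lesssim\|\nabla u\|_6$, we have $\|w''\|_\infty\le C_\tau$. The $L^{4/3}\to L^4$ dispersive estimate gives
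$$\|w'(t)\|_4\lesssim C_\tau+\int_t^{t+\tau}(s-t)^{-3/4}\|\mathcal V(s)\|_2\|w'(s)\|_4\,ds. \tag{4.1}$$

Consider the supremum of $\|w'\|_{L^{100}(I;L^4)}$ over late intervals $I$ of length $\tau$. For fixed $h$ it is finite, by $w\in L^\infty L^4$ and the Hardy–Littlewood–Sobolev inequality. That inequality also lets us absorb the integral in (4.1). So the supremum is bounded uniformly in $h$.

Letting $h\to0$ and using Sobolev's inequality, we get $u\in L^{100}L^\infty$ uniformly on unit intervals. Since $\|\mathcal V\|_2\lesssim1+\|u\|_\infty$, the product $\|\mathcal V\|_2\|w'\|_4$ is uniformly locally in $L^{50}$. Now (4.1) bounds $w'$ in $L^\infty L^4$. Hence $u$ is bounded.

*Higher derivatives.* Define, with suprema over large $n$,
$$\|\phi\|_{X^m}=\sup_n\sum_{l\le m}\|\nabla^l\phi\|_{Y([n,n+1])},\qquad\|\Phi\|_{Z^m}=\sup_n\sum_{l\le m}(\nabla^l\Phi)_n .$$
Clearly $u\in X^0$. Suppose $u\in X^m$, so that $w\in X^m$ for each $h$.

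Tile $\mathbb R^3$ by unit cubes $C$, with triples $C^*$. The function $DF$ vanishes to second order at zero, and $u$ is bounded. The Moser estimates therefore give
$$\|\mathcal V\|_{L^3(C)}\lesssim\|u\|_{L^6(C^*)}^2,\qquad\|\mathcal V\|_{W^{m,3}(C)}\lesssim\|u\|_{L^6(C^*)}\|u\|_{W^{m,6}(C^*)}.$$
Since $\|w\|_{L^2(C)}\le\|\nabla u\|_{L^2(C^*)}$, the product estimate yields
$$\|\mathcal Vw\|_{W^{m,6/5}(C)}\lesssim\|u\|_{H^1(C^*)}^2\big(\|w\|_{H^m(C)}+\|u\|_{W^{m,6}(C^*)}\big). \tag{4.2}$$

Sum over $C$. The sum of $\|u\|_{H^1(C^*)}^2$ over cubes far from all the $x_j$ is arbitrarily small for large $t$. On each unit time interval, only boundedly many cubes remain. So for every $\kappa>0$,
$$\|\mathcal Vw\|_{Z^m}\le C+\kappa\|w\|_{X^m}+C_\kappa\sup_{n,C}\|w\|_{L^2([n,n+1];H^m(C))}.$$
By Lemma 4.1, $\|w\|_{X^m}\lesssim\|\mathcal Vw\|_{Z^m}$. By the same lemma and $\|w\|_2\lesssim1$, the last supremum is at most $C\lambda^m+o_\lambda(1)\|\mathcal Vw\|_{Z^m}$.

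Choose $\kappa$ small and then $\lambda$ large. This bounds $\|\mathcal Vw\|_{Z^m}$ uniformly in $h$. Hence $u\in X^{m+1}$ and $\nabla^{m+1}u\in L^\infty(L^2+L^\infty)$. Induction, Sobolev's inequality and (4.2) finish the proof. $\square$

## 5. Proof of Theorem 2

### 5.1 Rapid convergence

Write $u=\sum R_j+\varepsilon$ by modulation. Fix $M\ge1$ and put
$$\delta(t)=\sup_{s\ge t}\|\varepsilon(s)\|_{H^1}+t^{-M}.$$
Let $t_0$ be large and $\delta=\delta(t_0)$. Then (H) holds, with $2\delta$, on every compact subinterval of $[t_0,\infty)$. We use Section 2 with $t_*=t_1$. Here $o(1)$ refers to $t_1\to\infty$ with $t_0$ fixed.

Letting $t_1\to\infty$ in (2.5) gives
$$\|\theta u\|_{Y([T,\infty))}\lesssim\delta T^{-\gamma/2}\qquad(T\ge t_0). \tag{5.1}$$
The total mass equals $\sum\|Q_j\|_2^2$. So Corollary 2.4 gives, as in (3.1),
$$|(\varepsilon,R_j)(t_0)|\lesssim\delta^2. \tag{5.2}$$

**Inserting derivatives.** By Lemma 4.2 and dispersion, for each fixed $m$ and large $t_0$,
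$$\|\nabla^m\sigma_k(t)\|_{L^1\cap L^2}+\|\nabla^mw_k(t)\|_{L^2+L^\infty}\lesssim_m r(t)^3,$$
uniformly in $t_1$. Let $\Psi_n(h)$ be the integral in (2.3). Then $\|\Psi_n\|_{C^m}\lesssim_mT_n^2$. For $l\le2$ and $\lambda\ge1$, interpolation gives
$$|\nabla^l\Psi_n(0)|\lesssim_m\lambda^2\sup_{|h|\le1}|\Psi_n(h)|+\lambda^{2-m}T_n^2 .$$
Take $\lambda=T_n^{\gamma/4}$ and $m$ large in terms of $M$. By (5.1), the right sides of (2.3) sum to $O(\delta^2T^{-\gamma})$ over $T_n\in[T,2T]$. The same interpolation applies to (2.4). Hence, for distinct $j,k\ge1$,
$$\Big|\int_{t_0}^{t_1}\langle\tilde\sigma_j,H_jw_k\rangle\,dt\Big|\lesssim\delta^2t_0^{-\gamma/2},\qquad\|w_k(t_0)\|_{H^2(B(x_j,4r))}\lesssim\delta t_0^{-\gamma/2}. \tag{5.3}$$

**An almost conserved action for each soliton.** Define
$$\mathcal E_j=(H_ju_j,u_j)-\int\tilde\zeta_jG(|u|^2)+2(\chi_ju,H_jb_j).$$
Equation (1.1) implies
$$2(i\tilde\zeta_jF(u),H_ju)-2(\tilde\zeta_jF(u),\partial_tu)=-\int(v_j\cdot\nabla\tilde\zeta_j)G(|u|^2).$$
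The computation in Corollary 2.4 therefore gives
$$\dot{\mathcal E}_j=2\sum_{k\ge1,\,k\ne j}(i\tilde\sigma_j,H_jw_k)-\int\big((\partial_t+v_j\cdot\nabla)\tilde\zeta_j\big)G(|u|^2).$$
The last term integrates to $O(\delta^4/t_0)$, by (2.1) and (5.1). Also $\mathcal E_j(t_1)=\mathcal S_j+o(1)$. Thus
$$\mathcal E_j(t_0)=\mathcal S_j+O(\delta^2t_0^{-\gamma/2})+o(1). \tag{5.4}$$

**Expansion at time $t_0$.** Put $\varepsilon_j=u_j-R_j$ and $w=\sum_{k\ge1,\,k\ne j}w_k$. Then
$$\varepsilon-\varepsilon_j=w+\sum_{k\ne j}(\chi_ku-R_k). \tag{5.5}$$
Errors of size $e^{-cr}$ are negligible, since $\delta\ge t_0^{-M}$. Up to such errors, the linear terms in the three parts of $\mathcal E_j$ add up to
$$2(F(R_j),\varepsilon_j)-2(F(R_j),\varepsilon)+2(F(R_j),w).$$
This is itself negligible, by (5.5).

The rest of $2(\chi_ju,H_jb_j)$ is $O(\delta^2t_0^{-\gamma/2})$, by (5.3). By (5.3) and (5.5), we may replace $(DF(R_j)\varepsilon,\varepsilon)$ by $(DF(R_j)\varepsilon_j,\varepsilon_j)$ at the same cost. Hence (5.4) becomes
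$$(H_j\varepsilon_j,\varepsilon_j)-(DF(R_j)\varepsilon_j,\varepsilon_j)\lesssim\delta^3+\delta^2t_0^{-\gamma/2}+o(1).$$
The pairings of $\varepsilon_j$ in (1.6) are $O(\delta^2+\delta t_0^{-\gamma/2})$. This follows from the orthogonality conditions, (5.2), (5.3) and (5.5). Therefore
$$\|\varepsilon_j\|_{H^1}^2\lesssim\delta^3+\delta^2t_0^{-\gamma/2}+o(1).$$

By (2.2),
$$\varepsilon=\sum_j\varepsilon_j-(N-1)\big(S(t_0-t_1)u_{\rm ex}(t_1)+w_0\big).$$
The free term is $o(1)$ in $H^1$. Since $u$ is bounded,
$$\|w_0\|_{H^1}\lesssim\|\sigma_0\|_{L^2W^{1,6/5}}\lesssim\delta^2\|\theta u\|_Y\lesssim\delta^3.$$
Let $t_1\to\infty$. We obtain $\|\varepsilon(t_0)\|_{H^1}\le\frac12\delta(t_0)$ for all large $t_0$. Taking suprema gives $\|\varepsilon(t)\|_{H^1}\le t^{-M}$ for large $t$. Since $M$ is arbitrary, integrating (1.5) proves (1.3).

### 5.2 Uniqueness

Once (1.3) is known, we can follow the argument of [CF]. Let $u,u'$ converge to the same sum of exact solitons $R_j$. By (1.3), Lemma 4.2 and interpolation, both converge faster than any power in $H^1\cap W^{1,\infty}$. Their difference $\phi$ therefore satisfies
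$$L\phi+\sum_jDF(R_j)\phi=O_{H^1}\big(t^{-10}\|\phi\|_{H^1}\big).$$
For every $K\ge1$, the number $D_K=\sup_{t\ge T}t^K\|\phi(t)\|_{H^1}$ is finite.

The symplectic pairings of $\phi$ with the tangent vectors at $R_j$ solve a linear system whose matrix has square zero, with forcing $O(t^{-10}\|\phi\|_{H^1})$. Integrating twice from infinity shows that they are $O(t^{-K-8}D_K)$.

Use the form (3.2), with $\zeta_j$ in place of $\chi_j$. Near the $j$th soliton it coincides with the form in (1.6), which the one-soliton linearized flow conserves. The derivatives of the coefficients $\nabla\Gamma(x/t)$ and $\varpi$ are $O(1/t)$. Hence $|\frac d{dt}\mathcal Q(\phi)|\lesssim t^{-1}\|\phi\|_{H^1}^2$.

The symplectic version of (1.6), localized as in Section 3, now gives
$$\|\phi(t)\|_{H^1}^2\lesssim\int_t^\infty\|\phi(s)\|_{H^1}^2\frac{ds}s+t^{-2K-16}D_K^2 .$$
The constant is independent of $K$. Thus $D_K^2\le C(K^{-1}+T^{-16})D_K^2$. For large $K$ and $T$, this forces $\phi=0$. $\square$

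## 6. Proof of Theorem 3

### Part (a)

Since $F(u)\in L^\infty L^1$, the weak limit $u_+$ of $S(-t)u(t)$ exists, and $u=S(t)u_++\mathcal DF(u)$.

Let $t_n\to\infty$ and $y_n\in\mathbb R^3$. The uniform local Strichartz bounds show that a subsequence of $u(t_n+s,y_n+\cdot)$ converges weakly in $H^1$, for each $s$, to a global solution $U(s)$. The corresponding translates of $S(t_n)u_+$ tend weakly to zero. So for every test function $\phi$ and $s>0$,
$$|\langle U(s),S(s)\phi\rangle|\lesssim\int_s^\infty(s')^{-3/2}\|\phi\|_1\,ds' .$$
Thus $S(-s)U(s)\rightharpoonup0$ as $s\to\infty$.

If $|y_n-x_j(t_n)|\to\infty$ for all $j$, then $U$ is small in $H^1$. It scatters, and therefore $U=0$.

If $y_n=x_j(t_n)$, then (AS) applies to $U$ after a Galilean transformation and a phase rotation. The free wave in (AS) must vanish. So $U$ converges to the orbit of a stable soliton. By one-soliton orbital stability backward in time, $U(0)$ lies on that orbit.

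Subtract from $u(t_n)$ the $N$ solitons obtained in this way. Every weak limit of translates of the remainder is zero. By Lions' vanishing lemma, the remainder tends to zero in $L^q$ for $2<q<6$. Since the sequence $t_n$ was arbitrary, (a) follows.

### Part (b)

We may increase $t_0$. This time we modulate all eight parameters of each soliton:
$$u=\sum R_j+\varepsilon,\qquad R_j=e^{i\alpha_j+iV_j\cdot(x-x_j)/2}Q_{j,\lambda_j}(x-x_j),$$
with $\varepsilon$ symplectically orthogonal to the tangent vectors. Then $\|\varepsilon\|_{H^1}+|V_j-v_j|+|\lambda_j-\omega_j|\lesssim\eta$. The standard modulation equations give
$$|\dot\lambda_j|+|\dot V_j|+|\dot x_j-V_j|+|\dot\alpha_j-\lambda_j-|V_j|^2/4|\lesssim\|\varepsilon\|_6^2+e^{-ct}. \tag{6.1}$$
With $\mathcal V=\sum DF(R_j)$, Taylor's formula and Hölder's inequality give
$$L\varepsilon+\mathcal V\varepsilon=\mathcal N,\qquad\|\nabla^l\mathcal N\|_{L^1\cap L^{6/5}}\lesssim\eta\|\varepsilon\|_{W^{l,6}}+e^{-ct}\quad(l=0,1). \tag{6.2}$$

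All time norms below are over $[t_0,t_1]$, with bounds uniform in $t_1$. Put
$$\|\phi\|_j=\|\langle x-x_j\rangle^{-\sigma}\phi\|_2,\qquad\ell(t)=\sum_j\|\varepsilon(t)\|_j.$$
Let $\varepsilon^\flat$ solve $L\varepsilon^\flat=\mathcal N$ with $\varepsilon^\flat(t_0)=\varepsilon(t_0)$. The Strichartz estimate gives
$$\|\varepsilon\|_{L^2L^6}\lesssim1+\|\ell\|_{L^2},\qquad\|\varepsilon^\flat\|_{L^2L^6}\lesssim1+\eta\|\ell\|_{L^2}. \tag{6.3}$$

**Local decay.** Fix a large $K$, an index $j$, and $t\ge t_0+K$. Assume $K\eta\le1$. On $[t-K,t]$, write $\varepsilon=\phi+\psi$, where
$$L\phi=-DF(R_j)\varepsilon,\qquad\phi(t-K)=0.$$
The function $\psi$ is the sum of $\varepsilon^\flat$, the wave generated by $\mathcal V\varepsilon$ before time $t-K$, and the waves generated afterwards by $DF(R_k)\varepsilon$ for $k\ne j$. Dispersion and (1.4) give
$$\|\psi(s)\|_j\lesssim\|\varepsilon^\flat(s)\|_6+\int_{t_0}^{t-K}\langle s-s'\rangle^{-3/2}\ell(s')\,ds'+C_K/t. \tag{6.4}$$

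Let $\tilde R$ be the exact soliton with parameters $\omega_j,v_j$ that has the same position and phase as $R_j$ at time $t$. Then
$$L\phi+DF(\tilde R)\phi=-DF(\tilde R)\psi+\big(DF(\tilde R)-DF(R_j)\big)\varepsilon .$$
By (6.1), the last coefficient is $O(K\eta e^{-c|x-x_j|})$. Let $P$ be $P_j$ transported to $\tilde R(t)$. It is bounded for the norm $\|\cdot\|_j$. Hypothesis (D) yields
$$\|P\varepsilon(t)\|_j\lesssim\|\psi(t)\|_j+\int_{t-K}^t\langle t-s\rangle^{-3/2}\big(\|\psi(s)\|_j+K\eta\,\ell(s)\big)\,ds. \tag{6.5}$$
After inserting (6.4), the values $\ell(s')$ with $s'<t-K$ appear with a kernel bounded by $C\mathbf 1_{t-s'>K}\langle t-s'\rangle^{-3/2}$. Its $L^1$ norm is $O(K^{-1/2})$.

Orthogonality gives $\|(1-P)\varepsilon\|_j\lesssim\eta\ell+|a_j^+|+|a_j^-|$. Here $a_j^\pm$ are the components along the eigenfunctions for $\pm\nu_j$, if these are present. They are bounded, and (6.1)–(6.2) give
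$$\dot a_j^\pm=\pm\nu_ja_j^\pm+O(\eta\|\varepsilon\|_6+e^{-ct}).$$
Integrate $a_j^+$ from $t_1$ and $a_j^-$ from $t_0$. This gives $\|a_j^\pm\|_{L^2}\lesssim1+\eta\|\varepsilon\|_{L^2L^6}$.

Combining these bounds with (6.3)–(6.5), we find
$$\|\ell\|_{L^2}\le C_K+C(K^{-1/2}+K\eta)\|\ell\|_{L^2}.$$
Choose $K$ large and then $\eta$ small. It follows that $\varepsilon\in L^2([t_0,\infty);L^6)$.

**The gradient.** Differentiate (6.2), and split $\nabla\varepsilon$ at frequency $\lambda$ in the term $\mathcal V\nabla\varepsilon$. The Strichartz and Bernstein inequalities give
$$\|\nabla\varepsilon\|_{L^2L^6}\lesssim C_\lambda+\|\mathcal VP_{>\lambda}\nabla\varepsilon\|_{L^2L^{6/5}}.$$
The source $\nabla(\mathcal V\varepsilon-\mathcal N)$ has $L^2(L^1\cap L^{6/5})$ norm $O(1+\|\nabla\varepsilon\|_{L^2L^6})$. Apply Lemma 4.1, sum over cubes using the exponential decay of $\mathcal V$, and use Young's inequality in $\ell^2$. The last term above is then at most $C+o_\lambda(1)\|\nabla\varepsilon\|_{L^2L^6}$. For large $\lambda$ it can be absorbed.

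Thus $L\varepsilon\in L^2([t_0,\infty);W^{1,6/5})$, and $S(-t)\varepsilon(t)$ converges in $H^1$. By (6.1), $\lambda_j$ and $V_j$ converge. This proves (b). $\square$
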